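\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}
\newenvironment{reminder}[1]{\medskip\noindent{\bf Reminder of #1 }\em}{\medskip}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\OV}{\textsf{\#OV}}
\newcommand{\kOV}{\textsf{\#$k$-OV}}
\newcommand{\ANDSYM}{\textsf{AND}\circ\textsf{SYM}}
\newcommand{\DISJ}{\textsc{Set-Disjointness}}

\title{Deterministic Approximate Counting\\ from Nondeterministic Communication Protocols}
\author{Claude}
\date{Autonomous unpublished manuscript}

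\begin{document}
\maketitle

\begin{abstract}
Chen and Wang [ITCS 2019] turned quantum communication protocols into deterministic counting algorithms. Their main application estimates the number of orthogonal pairs among $n$ vectors in $\{0,1\}^d$ ($\OV$), within additive error $\eps n^2$, in time $n\cdot 2^{O(\sqrt d)}$. This is near-linear when $d=o(\log^2 n)$.

We lower the exponent from $1/2$ to $1/4+o(1)$. Our algorithm applies to any function whose zeros can be covered by $d$ rectangles, and it only evaluates the function on a fixed sample obtained from expander graphs. For constant $\eps$ we obtain:
\begin{itemize}
\item \textbf{Orthogonal Vectors.} $\OV$ can be approximated deterministically in time $n\cdot 2^{d^{1/4+o(1)}}$, which is near-linear for $d\le(\log n)^{4-c}$ and any constant $c>0$. The same range of dimensions is reached for $\kOV$, even with $k=\polylog(n)$.
\item \textbf{Conjunctions of Symmetric Gates.} The fraction of assignments satisfying an $\ANDSYM$ circuit with $n$ variables and $m$ gates can be approximated deterministically in time $2^{(mn)^{1/4+o(1)}}$. This is $2^{o(n)}$ up to size $n^{3-c}$, where Chen and Wang reach $n^{2-c}$.
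\end{itemize}
The analysis rests on a recursive approximation of the disjointness matrix under an arbitrary product distribution.
\end{abstract}

\section{Introduction}

Given two lists of $n$ vectors in $\{0,1\}^d$, the problem $\OV_{n,d}$ asks for the number of orthogonal pairs with one vector from each list. Random sampling estimates this number within $\eps n^2$ in sublinear time. Doing so deterministically in near-linear time is a basic derandomization problem.

Chen and Wang~\cite{CW19} attacked it through communication complexity. They showed that an efficient quantum protocol of cost $C$ for a function yields a deterministic approximate counting algorithm with running time $n\cdot2^{O(C)}$. The $O(\sqrt d)$ protocol for \DISJ~\cite{AA05} then gives time $n\cdot 2^{O(\sqrt d)}$ for $\OV_{n,d}$. They asked whether near-linear time is possible in much higher dimension. We know of no later improvement of their bound.

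A better protocol cannot help, since $\Omega(\sqrt d)$ qubits are necessary in the worst case~\cite{Raz03}. However, counting pairs means taking an average under a \emph{product} distribution, and for such distributions disjointness is easier. There are two obstacles to using this. An approximation tailored to the input lists may be as hard to construct as the count itself. It may also be wrong on exactly the few pairs that a fast algorithm inspects. In this paper the approximation is used only in the analysis, where it is converted into upper and lower bounds that hold on every pair.

\subsection{Nondeterministic Protocols and Deterministic Approximate Counting}

We call $F:\cX_1\times\dots\times\cX_k\to\{0,1\}$ \emph{$d$-coverable} if, for every $S\subseteq[k]$, the set $F^{-1}(0)$ is a union of at most $d$ rectangles in $\prod_{i\in S}\cX_i\times\prod_{i\notin S}\cX_i$. In other words, across every cut of the players, $\neg F$ has a nondeterministic protocol with at most $d$ certificates. Our main result is the following.

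\begin{theorem}\label{thm:main}
Let $F$ be $d$-coverable, where $k\ge2$ and $d\ge4$, and let $0<\eps\le1/2$. There is a deterministic algorithm that, given lists $X_1,\dots,X_k$ of at most $n$ elements from $\cX_1,\dots,\cX_k$, outputs a number $E$ with
\[
\Bigl|\sum_{x_1\in X_1,\dots,x_k\in X_k}F(x_1,\dots,x_k)-E\Bigr|\le\eps\prod_{i=1}^k|X_i| .
\]
It uses $n\cdot2^{\Delta}$ evaluations of $F$ and $n\cdot 2^\Delta$ additional time, where
\[
\Delta=d^{1/4}\cdot\bigl(\log(dk/\eps)\bigr)^{O(\log\log d)} .
\]
The positions at which $F$ is evaluated depend only on $d$, $\eps$ and the lengths of the lists.
\end{theorem}

When $k$ and $1/\eps$ are at most $2^{\polylog(d)}$, we have $\Delta=d^{1/4+o(1)}$. The algorithm does not need to know the rectangles.

\subsubsection{\DISJ\ and Approximate $\OV$ and $\kOV$}

In $\kOV_{n,d}$ we are given $k$ lists of $n$ vectors in $\{0,1\}^d$, and we count the $k$-tuples that have no common $1$-coordinate. The case $k=2$ is $\OV_{n,d}$.

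\begin{theorem}\label{thm:ov}
$\kOV_{n,d}$ can be approximated deterministically within $\eps n^k$ in time
\[
n\cdot2^{d^{1/4}(\log(dk/\eps))^{O(\log\log d)}} .
\]
For every constant $c>0$, this is $n^{1+o(1)}$ when $d\le(\log n)^{4-c}$ and $k,1/\eps\le\polylog(n)$.
\end{theorem}

\paragraph*{Comparison with~\cite{CW19}.} For constant $\eps$, Theorems 1.3 and 1.4 of~\cite{CW19} give time $n\cdot2^{O(\sqrt d)}$ for $\OV$ and $n\cdot 2^{O(k\sqrt d)}$ for $\kOV$. In dimension $d=\log^3n$, for example, those bounds exceed brute force, while Theorem~\ref{thm:ov} is near-linear.

\begin{remark}
We do not reach the dimension $d=n^{o(1)}$ asked for in~\cite{CW19}. Their algorithm also produces an additive sketch of each list, which ours does not.
\end{remark}

\subsubsection{Approximate Counting for $\ANDSYM$ Circuits}

An $\ANDSYM$ circuit of size $m$ is a conjunction of $m$ gates, each a symmetric function of a subset of the variables.

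\begin{theorem}\label{thm:sym}
For constant $\eps>0$, the number of assignments satisfying an $\ANDSYM$ circuit of size $m$ on $n$ variables can be approximated deterministically within $\eps2^n$ in time $2^{(mn)^{1/4+o(1)}}$. The algorithm is a pseudorandom generator with seed length $(mn)^{1/4+o(1)}$.
\end{theorem}

For polynomial $m$, Theorem 1.6 of~\cite{CW19} has exponent $n^{1/2}m^{1/4+o(1)}$ up to logarithmic factors, and it allows any formula on top of the gates. For a conjunction we save a factor $n^{1/4-o(1)}$ in the exponent.

\subsection{Approximating \DISJ\ under Product Distributions}

The technical core is an approximation theorem. Here $\|g\|$ is the least total coefficient weight needed to write $g$ as a combination of bounded rank-one matrices (Section~\ref{sec:norm}).

\begin{theorem}\label{thm:approx}
Let $d\ge4$ and $0<\delta\le1/2$, and let $f$ be the disjointness matrix of two finite families of subsets of $[d]$. For every product distribution there is a matrix $g$ with entries in $[0,1]$ such that
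\[
\E|f-g|\le\delta
\qquad\text{and}\qquad
\log\|g\|\le d^{1/4}\bigl(\log(d/\delta)\bigr)^{O(\log\log d)} .
\]
\end{theorem}

\paragraph*{Proof idea.} Suppose the exponent $1/4$ is already known for smaller universes. If a set is covered by $N$ ``groups'' of $s$ coordinates each, taken from a short public list, then a Chebyshev polynomial combines the $N$ subproblems at cost about $\sqrt N\cdot s^{1/4}$. This is $d^{1/4}$ as long as $N\sqrt s\approx\sqrt d$. So we charge $\sqrt{|\Gamma|}$ for a group $\Gamma$, give each player a budget of about $\sqrt d$, and let the players remove from their sets every small group that is worth its price.

When no such group remains, one of two things happens. Either the two players distribute their remaining elements differently over some set of coordinates, and then reweighting the coordinates lowers a potential on a large subrectangle. Or they do not, and then a moment argument shows that their sets almost surely intersect. The groups have size at most $d^{3/4}$, so the recursion has depth $O(\log\log d)$.

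\subsection{Related Works}

\subsubsection{Disjointness under Product Distributions}

Babai, Frankl and Simon~\cite{BFS86} showed that the classical complexity of disjointness under product distributions is $\widetilde\Theta(\sqrt d)$; see~\cite{HMST26} for a recent short proof of the sharp upper bound.

The closest work to Theorem~\ref{thm:approx} is by Bottesch, Gavinsky and Klauck~\cite{BGK15}. Their Theorem 1 gives $\widetilde\Theta((d(I+1))^{1/4})$ as the constant-error quantum complexity under distributions of mutual information at most $I$. Thus the exponent $1/4$ first appears there. Theorem~\ref{thm:approx} is a small-error matrix analogue of their upper bound, with a larger lower-order factor.

We prove it from scratch for two reasons. First, we need error $\eps/\mathrm{poly}(d)$. Second, their protocol is described as one in which the players identify the uninteresting elements a priori, and we could not make an argument of that form work. Appendix~\ref{app:pruning} shows the difficulty. None of our results depends on~\cite{BGK15}.

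\subsubsection{Pseudorandomness}

The moment argument in Lemma~\ref{lem:overlap} uses the sifting, positivity and decoupling steps of Kelley and Meka~\cite{KM23}, in the matrix form due to Kelley, Lovett and Meka~\cite{KLM24}. Decomposing a matrix into dense pieces and a spread remainder also appears in~\cite{AFKLM24}. Those results lose quasi-polynomial factors in the density, which would be too much here. The pricing of groups and the reweighting potential are what avoid this loss.

The passage from average-case approximations to pointwise bounds follows Bazzi~\cite{Baz09} and Razborov~\cite{Raz09}. Merging lists along expanders is the generator of Impagliazzo, Nisan and Wigderson~\cite{INW94}. Kabanets et al.~\cite{KKLMO20} give generators for formulas with low-communication leaves, which are nontrivial up to nearly quadratic size.

\subsubsection{Exact Counting}

Chan and Williams~\cite{CW16} solve $\OV_{n,c\log n}$ exactly in time $n^{2-1/O(\log c)}$. Algorithms from depth-two linear circuits take time $n\cdot 2^{O(d)}$; see~\cite{Ye26} for a recent bound. Refutations of several fine-grained hypotheses, including SETH, were announced in October 2026 (see the introduction of~\cite{Chu26}). We do not use them, and we are not aware of a consequence that gives near-linear time for $d\ge\log^2n$.

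\section{Preliminaries}

Logarithms are to base two unless written $\ln$. For $p\in\mathbb R^d$ and $\Gamma\subseteq[d]$, we write $p(\Gamma)=\sum_{i\in\Gamma}p_i$. Arithmetic on list indices has unit cost.

\subsection{Disjointness Instances and a Matrix Norm}\label{sec:norm}

An \emph{instance of dimension $d$} consists of disjoint finite sets $X,Y$ with distributions $\mu,\nu$, together with sets $a_x,b_y\subseteq[d]$ for $x\in X$ and $y\in Y$. Its matrix is $f(x,y)=\mathbf 1[a_x\cap b_y=\emptyset]$. Expectations are under $\mu\times\nu$ unless stated otherwise. For a rectangle $R=A\times B$ we put $\vol(R)=\mu(A)\nu(B)$, and $\E_R$ denotes expectation conditioned on $R$. The conditional distribution is again a product.

For $g:X\times Y\to\mathbb R$, let $\|g\|$ be the minimum of $\sum_j|c_j|$ over all representations
\[
g(x,y)=\sum_jc_ju_j(x)v_j(y),\qquad |u_j|,|v_j|\le1 .
\]
This is a norm, and $\|gh\|\le\|g\|\|h\|$ for the entrywise product. Extending a matrix by zero from a rectangle does not increase it.

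\begin{definition}
$Q(d,\delta)$ is the least $Q\ge0$ such that every instance of dimension $d$ admits $g:X\times Y\to[0,1]$ with $\E|f-g|\le\delta$ and $\|g\|\le2^Q$.
\end{definition}

Since $f=\prod_i(1-\mathbf 1[i\in a_x]\mathbf 1[i\in b_y])$, we always have $Q(d,\delta)\le d$.

\subsection{Approximating Polynomials}

The next lemma is standard.

\begin{lemma}\label{lem:poly}
For $N\ge1$ and $0<\xi\le1/2$ there is a polynomial $P$ of degree $D=O(\sqrt N\log(1/\xi))$ with $P(0)=1$, with $0\le P\le1$ on $[0,N]$, and with $P\le\xi$ on $[1,N]$. It satisfies $|P'|\le2D^2/N$ on $[0,N]$, and $\|P(H)\|\le3\,(6\max\{1,\|H\|\})^D$ for every matrix $H$, where $P$ is applied entrywise.
\end{lemma}

\begin{proof}
Let $s=\lceil2\sqrt N\rceil$. Under the substitution $u=N\sin^2\phi$, the function $(\sin s\phi/(s\sin\phi))^2$ is a polynomial in $u$ of degree $s-1$. It equals $1$ at $u=0$, and on $(0,N]$ it lies between $0$ and $\min\{1,N/(s^2u)\}$. Let $P$ be its $\lceil\log(1/\xi)\rceil$-th power. The derivative bound is Markov's inequality for polynomials.

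Expand $P$ in the Chebyshev polynomials $T_l(1-2u/N)$, $l\le D$. The coefficients have absolute value at most $2$. The monomial coefficients of $T_l(1-2u/N)$ have absolute sum at most $T_l(3)\le6^l$. Hence those of $P$ have absolute sum at most $3\cdot6^D$, which gives the norm bound.
\end{proof}

\subsection{Expander Graphs}

\begin{theorem}[\cite{GG81}; see {\cite[Theorem 8.2]{HLW06}}]\label{thm:expander}
For every perfect square $N$ there is an $8$-regular multigraph on $N$ vertices whose nontrivial eigenvalues have absolute value at most $5\sqrt2$. The neighbors of a vertex are computable with $O(1)$ arithmetic operations.
\end{theorem}

A distribution $\pi$ on $X\times Y$ is \emph{$\lambda$-mixing} if $|\E_\pi[u(x)v(y)]-\E_\mu u\cdot\E_\nu v|\le\lambda$ whenever $|u|,|v|\le1$. In that case $|\E_\pi g-\E g|\le\lambda\|g\|$ for every $g$. For uniform $\mu$ and $\nu$, the endpoints of a random walk of length $\ell$ in the graph above are $(5\sqrt2/8)^\ell$-mixing.

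\section{Approximating the Disjointness Matrix}

In this section we prove Theorem~\ref{thm:approx}. Until Section~\ref{sec:recursion}, fix $0<\delta\le1/2$ and an instance of dimension $d\ge d_0$, where $d_0$ is a large absolute constant. We may assume that $\mu$ and $\nu$ have full support. Put $L=\log(d/\delta)$ and
\[
\gamma=\frac{d^{-1/8}}{100},\qquad \Lambda=40\sqrt{d\log d},\qquad r=2\lceil2L\rceil,\qquad M=(10d)^{2r+1},\qquad \eta=\frac1{4dM}.
\]
Then $\log(1/\eta)=O(L^2)$, $2\eta\le\delta/2$, $(3/4)^r\le\delta/2$, and $4\eta M=1/d\le\min\{\gamma,1/\Lambda\}$.

\subsection{Spread Vectors Overlap}

\begin{lemma}\label{lem:overlap}
Let $p$ and $q$ be independent random probability vectors in $\mathbb R^d$, each taking finitely many values. Suppose the following hold.
\begin{enumerate}
\item[(a)] For every $\Gamma\subseteq[d]$ there is $\sigma_\Gamma\in[0,1]$ such that each of the events $|p(\Gamma)-\sigma_\Gamma|>2\gamma$ and $|q(\Gamma)-\sigma_\Gamma|>2\gamma$ has probability at most $4\eta$.
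\item[(b)] For every $\Gamma$ with $1\le|\Gamma|\le d^{3/4}$, each of the events $p(\Gamma)\ge\sqrt{|\Gamma|}/\Lambda$ and $q(\Gamma)\ge\sqrt{|\Gamma|}/\Lambda$ has probability at most $4\eta$.
\end{enumerate}
Then $p$ and $q$ have disjoint supports with probability at most $\delta/2$.
\end{lemma}

\begin{proof}
A \emph{tilt} is a probability vector $\E[\varphi(p)\,p]$ or $\E[\varphi(q)\,q]$, where the scalar $\varphi$ takes values in $[0,M]$ and has mean $1$. Reweighting by $\varphi$ turns an event of probability $4\eta$ into one of probability at most $1/d$. So by (a), every tilt $t$ has $|t(\Gamma)-\sigma_\Gamma|\le3\gamma$. As $\bar p=\E p$ is itself a tilt, we get from (a) and (b) that
\begin{align}
t(\Gamma)&\le\bar p(\Gamma)+6\gamma&&\text{for all }\Gamma,\label{eq:tv}\\
t(\Gamma)&\le2\sqrt{|\Gamma|}/\Lambda&&\text{whenever }|\Gamma|\le d^{3/4}.\label{eq:spike}
\end{align}
Define the probability vector $z_i=0.9\,\bar p_i+0.1/d$ and the inner product $\langle u,v\rangle=\sum_iu_iv_i/z_i$.

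\medskip\noindent\textbf{Step 1: every tilt has $\langle t,t\rangle\le1.4$.}
Let $\rho_i=t_i/z_i\le10d$, so that $\langle t,t\rangle=\sum_it_i\rho_i$. Let $\tau_0=1/(60\gamma)\ge3$. By \eqref{eq:tv},
\[
\sum_{i:\rho_i\le\tau_0}t_i\rho_i\le\sum_i\bar p_i\rho_i+\tau_0\sum_i(t_i-\bar p_i)_+\le\frac1{0.9}+6\gamma\tau_0<1.22 .
\]
The other coordinates fall into at most $2\log d$ classes $\Gamma=\{i:\tau<\rho_i\le2\tau\}$, with $\tau=\tau_0,2\tau_0,\dots$. Fix a nonempty class. We have $z(\Gamma)\le t(\Gamma)/\tau$, hence $\bar p(\Gamma)\le t(\Gamma)/2$, and \eqref{eq:tv} gives $t(\Gamma)\le12\gamma$. Therefore
\[
|\Gamma|\le10d\,z(\Gamma)\le\frac{10d\,t(\Gamma)}{\tau}\le7200\,d\gamma^2\le d^{3/4}.
\]
Now \eqref{eq:spike} applies, and $t(\Gamma)^2\le4|\Gamma|/\Lambda^2\le40d\,t(\Gamma)/(\tau\Lambda^2)$. So the class contributes at most $2\tau\,t(\Gamma)\le80d/\Lambda^2=1/(20\log d)$. All classes together contribute at most $0.1$.

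\medskip\noindent\textbf{Step 2: moments.}
Let $p'$ be an independent copy of $p$, and let $S_j=\E\langle p,p'\rangle^j$. For $I\in[d]^j$ write $p_I=\prod_lp_{I_l}$ and $z_I=\prod_lz_{I_l}$. Expanding the power gives
\[
S_j=\sum_{I\in[d]^j}\frac{(\E p_I)^2}{z_I},\qquad
S_{j+1}=\sum_{I\in[d]^j:\,\E p_I>0}\frac{(\E p_I)^2}{z_I}\,\langle t^I,t^I\rangle,
\qquad\text{where } t^I=\frac{\E[p_I\,p]}{\E p_I}.
\]
If $\E p_I\ge1/M$, then $t^I$ is a tilt and Step 1 applies. For the other terms we use $\langle t^I,t^I\rangle\le10d$, $z_I\ge(10d)^{-j}$ and $\sum_I\E p_I=1$. They sum to at most $(10d)^{j+1}/M$, which is at most $0.1$ for $j<2r$. Thus $S_{j+1}\le1.4S_j+0.1$, and $S_0=1$ gives $S_{2r}\le1.5^{2r}$.

\medskip\noindent\textbf{Step 3: centering.}
Every probability vector $u$ has $\langle u,z\rangle=1$. So $Z=\langle p,p'\rangle-1$ equals $\langle p-z,p'-z\rangle$. In the induced inner product on tensors, $\E Z^j$ is the squared length of $\E(p-z)^{\otimes j}$, and is therefore nonnegative for every $j$. Consequently
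\[
\binom{2r}{r}\E Z^r\le\E(1+Z)^{2r}=S_{2r}\le2.25^r .
\]
Since $\binom{2r}r\ge3^r$ for $r\ge5$, the tensor $\E(p-z)^{\otimes r}$ has squared length at most $(3/4)^r$. Steps 2 and 3 give the same bound for $q$.

If $p$ and $q$ have disjoint supports, then $\langle p-z,q-z\rangle=-1$. As $r$ is even, this event has probability at most
\[
\E\langle p-z,q-z\rangle^r=\bigl\langle\E(p-z)^{\otimes r},\E(q-z)^{\otimes r}\bigr\rangle\le(3/4)^r\le\delta/2,
\]
by Cauchy--Schwarz.
\end{proof}

\subsection{Peeling Off Small Groups of Coordinates}

\begin{definition}
A \emph{peeling} of a rectangle $A\times B$ consists of:
\begin{itemize}
\item a \emph{dictionary} $\cD$ of nonempty subsets of $[d]$, each of size at most $d^{3/4}$;
\item a subfamily $\cD_v\subseteq\cD$ for every $v\in A\cup B$, whose \emph{cost} $c_v=\sum_{\Gamma\in\cD_v}\sqrt{|\Gamma|}$ is at most $3\Lambda\ln d$;
\item positive weights $w_1,\dots,w_d$.
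\end{itemize}
The \emph{residual sets} are $a_x^\circ=a_x\setminus\bigcup\cD_x$ and $b_y^\circ=b_y\setminus\bigcup\cD_y$. With $W_x=\sum_{i\in a^\circ_x}w_i$ and $W_y=\sum_{i\in b_y^\circ}1/w_i$, the \emph{potential} of the peeling is
\[
\Psi=\max_{x\in A}\bigl(W_xe^{c_x/\Lambda}\bigr)\cdot\max_{y\in B}\bigl(W_ye^{c_y/\Lambda}\bigr).
\]
\end{definition}

A common element of $a_x^\circ$ and $b_y^\circ$ forces $W_xW_y\ge1$. Hence
\begin{equation}\label{eq:meet}
a_x^\circ\cap b_y^\circ\ne\emptyset\quad\Longrightarrow\quad\Psi\ge e^{(c_x+c_y)/\Lambda}\ge1 .
\end{equation}

Let $\kappa=\gamma^2/8$. We say that a rectangle \emph{has level $j$} if it has a peeling with $|\cD|\le2jd/\eta$ and $\Psi\le d^2(1-\kappa)^j$. The whole space has level $0$, using the empty dictionary and unit weights. A subrectangle of a rectangle of level $j$ also has level $j$.

Let $J=O(d^{1/4}\log d)$ be the least integer with $d^2(1-\kappa)^J<1$. By \eqref{eq:meet}, on a rectangle of level $J$ the residual sets are always disjoint.

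\begin{lemma}\label{lem:step}
Suppose $R=A\times B$ has level $j$ and $\E_Rf>\delta$. Then some subrectangle $A'\times B'$ has level $j+1$, where one of $A',B'$ has relative measure at least $\eta$ and the other has relative measure at least $1/4$.
\end{lemma}

\begin{proof}
All measures in this proof are conditioned on $R$. Start with a peeling that witnesses level $j$. Call $v\in A\cup B$ \emph{active} if its residual set is nonempty and $c_v\le2\Lambda\ln d$. For active $x$, let $p_x$ be the probability vector with entries $w_i/W_x$ on $a_x^\circ$. For active $y$, let $q_y$ have entries $1/(w_iW_y)$ on $b_y^\circ$.

Repeat the following for as long as possible. Choose $\Gamma$ with $1\le|\Gamma|\le d^{3/4}$ such that the active $x$ with $p_x(\Gamma)\ge\sqrt{|\Gamma|}/\Lambda$ have measure at least $\eta$. Add $\Gamma$ to $\cD$, and to $\cD_x$ for each such $x$.

This raises $c_x$ by $\sqrt{|\Gamma|}\le\Lambda\ln d$, so the cost bound is preserved. It multiplies $W_x$ by $1-p_x(\Gamma)\le e^{-\sqrt{|\Gamma|}/\Lambda}$, so $\Psi$ does not increase. Each repetition lowers $\E|a_x^\circ|$ by at least $\eta$, so there are at most $d/\eta$ of them. Then do the same on $B$. Now $|\cD|\le2(j+1)d/\eta$, and it remains to lower the potential.

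\begin{description}
\item[Case 1: on one side, the inactive elements have measure at least $\eta$.]
By symmetry, let this side be $A$. Let $A'$ be its set of inactive elements and let $B'=B$. By \eqref{eq:meet} and $\Psi\le d^2$, the set $U=\bigcup_{x\in A'}a_x^\circ$ is disjoint from every $b_y^\circ$. Give weight $\xi$ to the coordinates in $U$ and weight $1/\xi$ to the others. The potential on $A'\times B'$ tends to $0$ as $\xi\to0$.

\item[Case 2: on both sides, the active elements have measure more than $1-\eta$.]
Let $p=p_x$ and $q=q_y$, where $x$ and $y$ are drawn independently, conditioned on being active. Since the peeling has stopped, condition (b) of Lemma~\ref{lem:overlap} holds. The supports of $p$ and $q$ are disjoint with probability at least $\E_Rf-2\eta>\delta/2$. So condition (a) fails for some $\Gamma$.

Let $\sigma$ and $\sigma'$ be medians of $p(\Gamma)$ and $q(\Gamma)$. One of the events $|p(\Gamma)-\sigma'|>\gamma$ and $|q(\Gamma)-\sigma|>\gamma$ has probability more than $4\eta$. Otherwise $|\sigma-\sigma'|\le\gamma$, and (a) would hold with $\sigma_\Gamma=\sigma'$. By symmetry, assume it is the first event. Replacing $\Gamma$ by its complement and $\sigma'$ by $1-\sigma'$ if necessary, we have $\Pr[p(\Gamma)<\sigma'-\gamma]>2\eta$. Put
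\[
A'=\{x\text{ active}:p_x(\Gamma)<\sigma'-\gamma\},\qquad B'=\{y\text{ active}:q_y(\Gamma)\ge\sigma'\}.
\]
These sets have measure at least $\eta$ and $1/4$, respectively.

Multiply the weights in $\Gamma$ by $1+h$, where $h=\gamma/2$. For $x\in A'$, this multiplies $W_x$ by at most $1+h(\sigma'-\gamma)$. For $y\in B'$, it multiplies $W_y$ by at most $1-\sigma'h/(1+h)\le1-\sigma'h+h^2$. So the new potential on $A'\times B'$ is at most
\[
\Psi\cdot e^{-h\gamma+h^2}=\Psi\cdot e^{-\gamma^2/4}\le(1-\kappa)\Psi .\qedhere
\]
\end{description}
\end{proof}

\subsection{Partitioning into Large Rectangles}

\begin{lemma}\label{lem:partition}
There are $2^{O(d^{1/4}L^3)}$ disjoint rectangles of total volume at least $1-\delta$, such that each of them either has level $J$ or satisfies $\E_Rf\le\delta$.
\end{lemma}

\begin{proof}
We maintain a partition of $X\times Y$ into nonempty rectangles, each labeled with a level $j(R)\le J$ that it has. Initially there is one rectangle, labeled $0$. Let $\theta=\kappa/(30\ln(1/\eta))$ and
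\[
\Phi=\sum_R\vol(R)^{1-\theta}(1-\kappa)^{j(R)},
\]
so that $\Phi=1$ at the start.

While some $R=A\times B$ has label $j<J$ and $\E_Rf>\delta$, apply Lemma~\ref{lem:step}. By symmetry, assume that $A'$ and $B'$ have relative measures $\alpha\ge\eta$ and $\beta\ge1/4$. Replace $R$ by $(A\setminus A')\times B$ and $A'\times(B\setminus B')$ with label $j$, and $A'\times B'$ with label $j+1$, omitting empty pieces. This multiplies the contribution of $R$ to $\Phi$ by
\begin{equation}\label{eq:factor}
(1-\alpha)^{1-\theta}+\alpha^{1-\theta}\bigl[(1-\beta)^{1-\theta}+(1-\kappa)\beta^{1-\theta}\bigr].
\end{equation}
We use $(1-u)^{1-\theta}\le1-u+\theta u$ for $u\in[0,1]$, together with $\beta^{-\theta}\le4^\theta\le1+3\theta$ and $\alpha^{-\theta}\le e^{\kappa/30}\le1+\kappa/15$. The bracket is at most $1+\beta(4\theta-\kappa)\le1+\theta-\kappa/4\le1$. Hence \eqref{eq:factor} is at most $1+\alpha(2\theta+\kappa/15-\kappa/4)\le1$, and $\Phi$ never increases.

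Every step increases the number of rectangles or raises a label, so the process stops. At that point each rectangle is of one of the two required types, and
\[
\sum_R\vol(R)^{1-\theta}\le(1-\kappa)^{-J}\le2d^2 .
\]
Let $v_0=(\delta/(2d^2))^{1/\theta}$. The rectangles of volume less than $v_0$ have total volume at most $2d^2v_0^\theta=\delta$. Discard them. At most $1/v_0$ rectangles remain, and $\log(1/v_0)=O(L/\theta)=O(d^{1/4}L^3)$.
\end{proof}

\subsection{Approximating a Fully Peeled Rectangle}

Put $\delta'=(\delta/d)^5$ and $Q^*=\max_{1\le s\le d^{3/4}}Q(s,\delta')/s^{1/4}$.

\begin{lemma}\label{lem:leaf}
If $R=A\times B$ has level $J$, then there is $g_R:R\to[0,1]$ with $\E_R|f-g_R|\le\delta$ and $\log\|g_R\|=O(d^{1/4}L^5(1+Q^*))$.
\end{lemma}

\begin{proof}
Fix a peeling that witnesses level $J$. It has $\log(1+|\cD|)=O(L^2)$. Since the residual sets are disjoint, $f(x,y)=1$ exactly when no $\Gamma\in\cD_x\cup\cD_y$ meets $a_x\cap b_y$.

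For a power of two $s\le d^{3/4}$, say that $\Gamma$ has \emph{scale} $s$ if $s\le|\Gamma|<2s$. Fix a scale $s$ and one side, say $A$. Let $H^*(x,y)$ be the number of $\Gamma\in\cD_x$ of scale $s$ that meet $a_x\cap b_y$. Then $f$ is the product of the indicators $\mathbf 1[H^*=0]$ over the $O(\log d)$ choices of scale and side. We approximate each indicator separately.

By the cost bound, each $\cD_x$ has at most
\[
N=\lceil3\Lambda\ln d/\sqrt s\,\rceil=O\bigl(\sqrt{d/s}\,L^{3/2}\bigr)
\]
members of scale $s$. Note that $N\le d$.

For $\Gamma\in\cD$ of scale $s$, let $A_\Gamma=\{x\in A:\Gamma\in\cD_x\}$, and ignore $\Gamma$ if this set is empty. On $A_\Gamma\times B$, with the conditional distribution, the sets $a_x\cap\Gamma$ and $b_y\cap\Gamma$ form an instance of dimension $|\Gamma|$. Let $g_\Gamma$ be a $[0,1]$-valued approximation of it with error $\delta'$ and $\log\|g_\Gamma\|\le2Q^*s^{1/4}$. Define
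\[
H(x,y)=\sum_{\Gamma\text{ of scale }s}\mathbf 1[x\in A_\Gamma]\,\bigl(1-g_\Gamma(x,y)\bigr).
\]
Then $0\le H\le N$, and
\[
\E_R|H-H^*|\le\delta'\sum_\Gamma\Pr_R[x\in A_\Gamma]\le N\delta',
\qquad
\|H\|\le2^{O(L^2+Q^*s^{1/4})}.
\]

Take $P$ from Lemma~\ref{lem:poly} with $\xi=\delta/(2d)$. Its degree is $D=O(\sqrt N L)=O((d/s)^{1/4}L^{7/4})$. Since $H^*$ is an integer in $[0,N]$, and $D^2=O(dL^2)$ with $L\le d/\delta$, we have
\[
\E_R\bigl|P(H)-\mathbf 1[H^*=0]\bigr|\le\frac{2D^2}{N}\cdot N\delta'+\frac{\delta}{2d}\le\frac\delta d .
\]
Moreover, $\log\|P(H)\|\le O(D(L^2+Q^*s^{1/4}))=O(d^{1/4}L^4(1+Q^*))$.

Let $g_R$ be the product of the matrices $P(H)$ over all scales and both sides. All factors take values in $[0,1]$, so their errors add up to at most $\delta$. The logarithms of their norms also add, which gives the stated bound.
\end{proof}

\subsection{The Recursion}\label{sec:recursion}

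\begin{reminder}{Theorem~\ref{thm:approx}}
For $d\ge4$ and $0<\delta\le1/2$, we have $Q(d,\delta)\le d^{1/4}(\log(d/\delta))^{O(\log\log d)}$.
\end{reminder}

\begin{proof}
Let $d\ge d_0$, and take the rectangles from Lemma~\ref{lem:partition}. Set $g=g_R$ on those of level $J$, and $g=0$ everywhere else. Then $\E|f-g|\le2\delta$ and $\|g\|\le\sum_R\|g_R\|$. Therefore
\begin{equation}\label{eq:rec}
Q(d,2\delta)=O\bigl(d^{1/4}L^5(1+Q^*)\bigr).
\end{equation}

For $K\ge1$ and $\ell\ge\max\{1,\log K\}$, define
\[
G(K,\ell)=1+\max_{1\le d\le K}Q(d,2^{-\ell})/d^{1/4}.
\]
For $d_0\le d\le K$, apply \eqref{eq:rec} with $\delta=2^{-\ell-1}$. Here $L\le3\ell$ and $\delta'=2^{-5L}\ge2^{-15\ell}$. For $d<d_0$, use $Q\le d$. This gives an absolute constant $C$ with
\[
G(K,\ell)\le C\ell^5\,G(K^{3/4},15\ell).
\]
Start from $K=d$ and $\ell=\log(d/\delta)$. After $t=O(\log\log d)$ iterations the first argument is below $d_0$, where $G=O(1)$. Since $15^t\le(\log d)^{O(1)}\le\ell^{O(1)}$, we conclude that
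\[
G(d,\ell)\le O(1)\cdot\bigl(C(15^t\ell)^5\bigr)^t=\ell^{O(\log\log d)}.\qedhere
\]
\end{proof}

\section{Approximate Counting Algorithms from Expanders}

\subsection{Expanders Fool \DISJ}

The approximation in Theorem~\ref{thm:approx} is accurate only on average, and an expander sees a tiny fraction of all pairs. We bridge this gap with the squaring argument of~\cite{Baz09,Raz09}.

\begin{lemma}\label{lem:fool}
Consider an instance of dimension $d$, and let $Q=Q(d,\eps/(2d^3))$. If $\pi$ is $\lambda$-mixing with $\lambda\le\eps/(10d^34^Q)$, then $|\E_\pi f-\E f|\le\eps$.
\end{lemma}

\begin{proof}
Put $\delta=\eps/(2d^3)$. Let $\chi_i(x,y)=\mathbf 1[i\in a_x]\mathbf 1[i\in b_y]$, so that $\|\chi_i\|\le1$. For $t\le d+1$ let $f_t=\prod_{i<t}(1-\chi_i)$. Then $f_{d+1}=f$ and
\[
f_t=1-\sum_{i<t}\chi_if_i .
\]
Each $f_i$ is a disjointness matrix, so there is a $[0,1]$-valued $g_i$ with $\E|f_i-g_i|\le\delta$ and $\|g_i\|\le2^Q$. Define
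\[
U_t=\Bigl(1-\sum_{i<t}\chi_ig_i\Bigr)^2,\qquad V=1-\sum_{i\le d}\chi_iU_i .
\]
Where $f_t=1$, every $\chi_i$ with $i<t$ vanishes, so $U_t=1$. Where $f_t=0$,
\[
0\le U_t=\Bigl(\sum_{i<t}\chi_i(f_i-g_i)\Bigr)^2\le d\sum_{i<t}|f_i-g_i| .
\]
Thus $U_t\ge f_t$ everywhere, and $\E(U_t-f_t)\le d^2\delta$. It follows that $V\le f$ everywhere, and $\E(f-V)\le d^3\delta$.

Both $U_{d+1}$ and $V$ have norm at most $1+d(1+d2^Q)^2\le5d^34^Q$. So their expectations under $\pi$ and under $\mu\times\nu$ differ by at most $\eps/2$. Hence
\[
\E f-\eps\le\E_\pi V\le\E_\pi f\le\E_\pi U_{d+1}\le\E f+\eps .\qedhere
\]
\end{proof}

\subsection{The Counting Algorithm}

\begin{reminder}{Theorem~\ref{thm:main}}
The average of a $d$-coverable function over a product of $k$ lists of length at most $n$ can be approximated deterministically within $\eps$, using $n\cdot2^\Delta$ time and evaluations at fixed positions, where $\Delta=d^{1/4}(\log(dk/\eps))^{O(\log\log d)}$.
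\end{reminder}

\begin{proof}
We may assume that the lists are nonempty. By adding dummy players, we may also assume that $k$ is a power of two. Extend each list cyclically to length $N=\lceil\sqrt{2kn/\eps}\,\rceil^2$. This changes the uniform distribution on each list by at most $n/N\le\eps/(2k)$ in total variation. So it changes the average of $F$ by at most $\eps/2$.

Choose an even $\ell$ for which $\lambda=(5\sqrt2/8)^\ell$ meets the requirement of Lemma~\ref{lem:fool} with error $\eps/(2k)$. By Theorem~\ref{thm:approx}, we can take $\ell=d^{1/4}(\log(dk/\eps))^{O(\log\log d)}$.

To \emph{merge} two lists of the same square length $N'$, index both by the vertices of the graph in Theorem~\ref{thm:expander}. For every walk of length $\ell$, output the entry of the first list at its start together with the entry of the second list at its end. The new list has length $N'8^\ell$, which is again a square. The algorithm merges the $k$ lists along a complete binary tree and computes the average of $F$ on the final list. Multiplying by $\prod_i|X_i|$ gives $E$.

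For correctness, perform the merges one at a time, and track the average of $F$ over the product of the current lists. Consider one merge, and fix an entry in each of the other current lists. Apply coverability to the cut between the players of the first merged list and everyone else. It shows that the zeros of the remaining two-argument function are covered by $d$ rectangles. That function is therefore a disjointness matrix of dimension $d$, with one coordinate for each rectangle.

By Lemma~\ref{lem:fool}, the merge changes its average by at most $\eps/(2k)$. The same bound holds after averaging over the fixed entries. The $k-1$ merges thus change the average of $F$ by at most $\eps/2$ in total.

The final list has $N8^{\ell\log k}$ entries, and each is generated with $\mathrm{poly}(k,\ell)$ operations. This is within the claimed bound, and the positions do not depend on the contents of the lists.
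\end{proof}

\subsection{Counting Orthogonal Tuples and Solutions to $\ANDSYM$ Circuits}

\begin{proof}[Proof of Theorem~\ref{thm:ov}]
Let $F$ be the indicator that $k$ vectors have no common $1$-coordinate. For each coordinate, the tuples that are all $1$ there form a rectangle across every cut. So $F$ is $d$-coverable. It can be evaluated in time $O(kd)$, and Theorem~\ref{thm:main} applies.

For $d\le(\log n)^{4-c}$ and $k,1/\eps\le\polylog(n)$, we have
\[
\Delta\le(\log n)^{1-c/4}\cdot(\log\log n)^{O(\log\log\log n)}=o(\log n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Use one player for each variable, with the list $(0,1)$. Fix a cut and a gate. Split the zeros of the gate according to the number of its inputs that are $1$ on the first side of the cut. This gives at most $n+1$ rectangles, so the circuit is $m(n+1)$-coverable. Theorem~\ref{thm:main} then gives a list of $2^{(mn)^{1/4+o(1)}}$ assignments that does not depend on the circuit. An index into this list is the seed.
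\end{proof}

\section*{Open Problems and Future Directions}

\begin{itemize}
\item Can $\OV$ be approximated deterministically in near-linear time for every $d=\polylog(n)$, or for $d=n^{o(1)}$? The lower bound of~\cite{BGK15} says that quantum protocols cannot go below the exponent $1/4$, even under product distributions. Our sandwiching step would work equally well with unbounded $L_2$ approximations, and we know no such limit for those.

\item How small can $Q(d,\delta)$ be? An Arthur--Merlin protocol with proof length $T$ for inner product on $m$ bits gives a union of $2^T$ rectangles that agrees with it on $2/3$ of all inputs. By Lindsey's lemma, this forces $Q(2^T,1/12)\ge m/2-4$. So a bound $Q(d,1/12)\le d^{o(1)}$ would give $T=\omega(\log m)$, the long-sought lower bound discussed in~\cite{CW19}. Can an algorithm that reads the coordinates of the vectors avoid this obstacle?

\item Can the factor $(\log(d/\eps))^{O(\log\log d)}$ be removed, giving near-linear time for all $d=o(\log^4n)$?
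\end{itemize}

\appendix

\section{Why Discarding Elements Locally Is Not Enough}\label{app:pruning}

A natural route to the exponent $1/4$ is to let each player keep about $\sqrt d$ elements, without communicating, and then search only those elements for a common one. The following example shows that this can miss almost every intersection. It is not used in the proofs above.

\begin{proposition}
For infinitely many $d$ there is an instance of dimension $d$ whose sets intersect with probability $1/2+o(1)$, and which has the following property. For any choice of subsets $a'_x\subseteq a_x$ and $b'_y\subseteq b_y$ of size at most $d^{0.52}$, the probability that $a'_x$ meets $b_y$ or that $a_x$ meets $b'_y$ is $o(1)$.
\end{proposition}

\begin{proof}
Let $W$ contain each point of $\{0,1,2\}^t$ independently with probability $2^{-t/3}$. Let $x$ and $y$ be independent and uniform in $\{0,1,2\}^t$. Put $a_x=\{w\in W:w_j\ne x_j\text{ for all }j\}$, and define $b_y$ in the same way. Let $Z\sim\mathrm{Bin}(t,1/3)$ be the number of positions where $x$ and $y$ agree.

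Given $x$ and $y$, the size of $a_x\cap b_y$ is binomial with mean $2^{Z-t/3}$. Also, $|Z-t/3|\ge t^{1/4}$ with probability $1-o(1)$. So, up to probability $o(1)$, the sets intersect exactly when $Z>t/3$. By Markov's inequality we can fix $W$ so that this still holds and $|W|\le d:=\lceil2\cdot3^t2^{-t/3}\rceil$. The sets then intersect with probability $1/2+o(1)$.

Fix $x$ and $w\in a_x$. The event $w\in b_y$ has probability $(2/3)^t$, and conditioned on it, $Z\sim\mathrm{Bin}(t,1/2)$. Writing $h_2$ for binary entropy, we get
\[
\Pr_y[w\in b_y,\ Z\le0.34t]\le(2/3)^t\,2^{(h_2(0.34)-1)t}\le2^{-0.66t}.
\]
Since $d^{0.52}=O(2^{0.651t})$ and $\Pr[Z>0.34t]=o(1)$, a union bound shows that $a'_x$ meets $b_y$ with probability $o(1)$. The other side is symmetric.
\end{proof}

\end{document}
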